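\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Cr}{C_r^*}
\newcommand{\ind}{\mathbf 1}
\newcommand{\M}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sr}{\operatorname{sr}}

\title{Failure of selflessness over the Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

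\begin{document}
\begin{abstract}
It is an open question whether every simple reduced group $C^*$-algebra of a nontrivial group is selfless. We show that the corresponding statement for ample groupoids is false. We construct a minimal principal groupoid over the Cantor set whose reduced $C^*$-algebra is simple and uniquely tracial, but has infinite stable rank and fails strict comparison. This algebra is generated by a representation of a free group by signed permutations. We also construct a minimal, topologically free action of an amenable group on the Cantor set whose crossed product is not $\mathcal Z$-stable. The main proof imitates rank-one projections by placing phases on the edges of expander graphs, and then applies a Borsuk--Ulam argument.
\end{abstract}
\maketitle

\section{Introduction}

Robert's notion of selflessness \cite{Robert} has become the main tool for proving strict comparison and stable rank one outside the nuclear setting. Reduced $C^*$-algebras are known to be selfless for nonabelian free groups \cite{AGKEP}, for groups with Ozawa's property $\mathrm P_{\mathrm{PHP}}$ \cite{Ozawa}, and for nontrivial $C^*$-simple linear groups \cite{Vigdorovich}. Cascioli \cite{Cascioli} recently added the free Burnside groups of odd exponent at least $557$, so even a group law is no obstruction. Behind these results lies the question of whether simplicity alone is enough; see \cite{Robert}, \cite[Problem~XCI]{STW} and \cite{BellVirtual}.

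For general $C^*$-algebras it is not. Villadsen \cite{Villadsen98,Villadsen99} constructed simple algebras with perforated $K$-theory, and uniquely tracial ones of higher stable rank. Irregularity of this kind also occurs in crossed products \cite{GiolKerr} and in twisted groupoid algebras \cite{LiRaad,KM}. In these constructions it is supplied by an underlying space of infinite dimension. A discrete group offers no such space, and neither does an \emph{ample} groupoid, that is, an \'etale groupoid with totally disconnected unit space. One may therefore hope that simple algebras built from purely combinatorial data are always regular. This is so for free minimal actions of amenable groups on the Cantor set; see \cite{KerrSzabo} and the recent developments reviewed in \cite{BellCrossed}, where nonnuclear selfless crossed products are also obtained.

We show that the hope fails, even for untwisted principal groupoids with a unique trace.

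\begin{maintheorem}\label{thm:main}
There is a second countable, Hausdorff, minimal, principal, ample groupoid $\cG$, with unit space the Cantor set, such that $A=\Cr(\cG)$ has the following properties.
\begin{enumerate}
\item The algebra $A$ is simple and has a unique tracial state $\tau$.
\item The stable rank of $A$ is infinite.
\item There are positive matrices $a_k$ over $A$ such that $d_\tau(a_k)\to0$, while $a_k$ is not Cuntz subequivalent to the unit of $\M_k(A)$.
\end{enumerate}
In particular, $A$ does not have strict comparison and is not selfless.
\end{maintheorem}

\begin{maincorollary}\label{cor:monomial}
There are a subgroup $H$ of the free group $\mathbb F_\infty$ and a character $\varepsilon:H\to\{\pm1\}$ such that the representation $\operatorname{Ind}_H^{\mathbb F_\infty}\varepsilon$ generates a simple, uniquely tracial, infinite-dimensional $C^*$-algebra which is not selfless.
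\end{maincorollary}

The question for countable groups is the case in which $H$ is normal and $\varepsilon$ is trivial. We do not settle that case; Remark~\ref{rem:groups} explains why our example cannot be a reduced group $C^*$-algebra.

To our knowledge, Theorem~\ref{thm:main} gives the first simple, stably finite $C^*$-algebra with a Cantor spectrum diagonal for which strict comparison or stable rank one fails. The failure is invisible in the comparison theory of clopen sets. Indeed, the diagonal of $A$ is also the diagonal of a unital UHF subalgebra, and $\cG$ has dynamical comparison. In the opposite direction, Boldrini and Prasad \cite{BP} found crossed products with strict comparison arising from actions without dynamical comparison.

The algebra in Theorem~\ref{thm:main} is not exact. If we allow isotropy and more than one trace, a simpler form of the construction gives a nuclear crossed product.

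\begin{maintheorem}\label{thm:amenable}
There is a countable amenable group $H$ with a minimal, topologically free, uniquely ergodic action on the Cantor set $X$ such that the simple nuclear $C^*$-algebra $C(X)\rtimes H$ fails strict comparison of projections. In particular, it is not $\mathcal Z$-stable.
\end{maintheorem}

Thus freeness cannot be weakened to topological freeness in the regularity theorems for amenable groups acting on the Cantor set. Minimal actions of amenable groups that are topologically free but not essentially free were found by Joseph \cite{Joseph}, and $\mathcal Z$-stability was established for examples of this kind in \cite{GGGKN}. The obstruction in Theorem~\ref{thm:amenable} is the Chern class obstruction of \cite{Villadsen98}. Our contribution there is its realization by a Cantor system.

\subsection*{Proof strategy}

We build $\cG$ from automorphisms of a rooted tree, defined recursively through their sections. At each level, most letters are \emph{active}: the generators act on them as on an expander, and their sections are new, independent free generators. The remaining letters are \emph{terminal}: there the generators act through a finite abelian group and have trivial sections.

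The terminal letters have small measure, but they influence the norm. The use of finite pieces for this purpose goes back to Higson, Lafforgue and Skandalis \cite{HLS}; see also \cite{Willett} and, for minimal systems, \cite{Elek}. Here they ensure that assigning arbitrary phases to the edges of the expanders gives an approximate representation of $A$. Hence high-dimensional tori of approximate representations exist, although the unit space has dimension zero and all isotropy is trivial.

Let $\xi$ be a vector on the vertices of an expander, with almost all coordinates equal to $\pm1$. If the edge from $w$ to $v$ receives a phase interpolating $\xi_v\xi_w$, the normalized adjacency matrix becomes close to the projection onto $\mathbb C\xi$. The phases are even in $\xi$, whereas the approximate eigenvector is odd. The necklace parametrization of Hobby and Rice \cite{HobbyRice} provides a sphere of such vectors, of dimension proportional to the number of vertices. A Borsuk--Ulam argument then produces a kernel for every small perturbation of a fixed rectangular matrix. As in \cite{Villadsen99}, an additional disc parameter is needed to reach the stable rank.

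\section{Preliminaries and the invertibility criterion}\label{sec:criterion}

\subsection{Groupoids of germs}\label{subsec:germs}

Let $G$ be a countable group of homeomorphisms of the Cantor set $X$, and suppose that every element of $G$ has a clopen set of fixed points. Two elements that agree at a point then agree near it. The groupoid of germs $\cG$ is therefore the orbit equivalence relation, with a basis of compact open sets given by the graphs of restrictions of elements of $G$ to clopen sets. It is second countable, Hausdorff, principal and ample.

The regular representations of $\cG$ act on the orbits. Consequently, $\Cr(\cG)$ is the $C^*$-algebra on $\ell^2(X)$ generated by the multiplication operators from $C(X)$ and the permutation unitaries $u_g$, $g\in G$. If the action is minimal, this algebra is simple. Its tracial states correspond, by restriction to $C(X)$, to the invariant probability measures. For these standard facts, see \cite[Sections~II.4 and II.5]{Renault}.

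\subsection{Stable rank and strict comparison}

Let $A$ be a unital $C^*$-algebra. A rectangular matrix $b$ over $A$ is \emph{left invertible} if $vb$ is an identity matrix for some matrix $v$, or equivalently if $b^*b$ is invertible. The \emph{stable rank} $\sr(A)$ is the least $r$ such that left invertible columns are dense in $A^r$, and is infinite if there is no such $r$. We need the following standard consequence.

\begin{lemma}\label{lem:rectangular}
If $\sr(A)\leq k+1$, then left invertible matrices are dense in $\M_{(m+k)\times m}(A)$ for every $m\geq1$.
\end{lemma}

\begin{proof}
The case $m=1$ follows from the definition. Let $m\geq2$ and $b\in\M_{(m+k)\times m}(A)$. After a small perturbation, the first column of $b$ is left invertible. Its length exceeds the Bass stable rank of $A$, which is at most $\sr(A)$ by \cite[Theorem~2.3]{Rieffel}. Hence a product $u$ of elementary matrices carries it to the first basis column, and
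\[
 ub=\begin{pmatrix}1&*\\0&b'\end{pmatrix}.
\]
By induction, an arbitrarily small perturbation makes $b'$ left invertible. It makes $ub$ left invertible as well.
\end{proof}

We extend a tracial state $\tau$ to matrices over $A$ using the unnormalized matrix trace. For positive matrices $a,b$, write $a\precsim b$ if $a$ is a norm limit of elements $x^*bx$, and put $d_\tau(a)=\lim_n\tau(a^{1/n})$. \emph{Strict comparison by $\tau$} means that $d_\tau(a)<d_\tau(b)$ implies $a\precsim b$.

If $\tau$ is faithful and $A\neq\mathbb C$, then $(A,\tau)$ is \emph{selfless} when the diagonal embedding of $A$ into some norm ultrapower extends to a trace-preserving embedding of the reduced free product $(A,\tau)*(A,\tau)$. We only use that selflessness implies stable rank one and strict comparison by $\tau$ \cite[Theorem~3.1]{Robert}.

\subsection{The obstruction matrices}

Both irregularity statements in Theorem~\ref{thm:main} come from one sequence of matrices. Throughout, put $m_k=10^7k$.

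\begin{theorem}[Obstruction matrices]\label{thm:matrices}
There are finite sets $Y_1,Y_2,\ldots$, each with at least two elements, and a countable group $G$ of homeomorphisms of $X=\prod_nY_n$ with the following properties, where $X_n=Y_1\times\cdots\times Y_n$.
\begin{enumerate}
\item\label{it:fix} Every element of $G$ has a clopen set of fixed points.
\item\label{it:sym} The group $G$ preserves the product $\mu$ of the uniform measures, and contains $\Sym(X_n)$, acting on the first $n$ coordinates, for every $n$.
\end{enumerate}
Moreover, let $A$ be the reduced $C^*$-algebra of the groupoid of germs, and let $\tau$ be the trace given by $\mu$. For every $k\geq1$, there is $c_k\in\M_{m_k}(A)$ such that:
\begin{enumerate}
\setcounter{enumi}{2}
\item\label{it:trace} $\tau\bigl((1-c_k)^*(1-c_k)\bigr)\leq4/|X_k|$;
\item\label{it:kernel} whenever $y\in\M_{m_k}(A)$ satisfies $\|y-c_k\|<1/10$ and $x\in\M_{k\times m_k}(A)$ is arbitrary, the matrix $\binom yx$ is not left invertible.
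\end{enumerate}
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
By \eqref{it:sym}, the action is minimal and $\mu$ is its only invariant probability measure. Together with \eqref{it:fix} and Subsection~\ref{subsec:germs}, this gives the assertions about $\cG$, simplicity and the trace.

By \eqref{it:kernel}, the matrix $\binom{c_k}0$ is not a limit of left invertible matrices. Lemma~\ref{lem:rectangular} gives $\sr(A)>k+1$ for every $k$.

Put $a_k=(\frac12-|c_k|)_+$, and let $p$ be its support projection in the tracial von Neumann closure. Since $\|c_kp\|\leq\frac12$, we have $p(1-c_k)^*(1-c_k)p\geq p/4$. Hence \eqref{it:trace} gives
\[
 d_\tau(a_k)=\tau(p)\leq16/|X_k|\longrightarrow0.
\]
Suppose that $a_k\precsim1_k$, and choose $x\in\M_{k\times m_k}(A)$ with $\|x^*x-a_k\|<\frac14$. Since $t^2+(\frac12-t)_+\geq\frac14$ for $t\geq0$, the element $c_k^*c_k+x^*x$ is invertible. This contradicts \eqref{it:kernel}.
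\end{proof}

Property \eqref{it:sym} also gives the two additional features mentioned in the introduction. The algebra $\bigotimes_n\M_{|Y_n|}$ lies between $C(X)$ and $A$. Furthermore, if $U,V$ are clopen and $\mu(U)\leq\mu(V)$, then an element of some $\Sym(X_n)$ maps $U$ into $V$.

\begin{proof}[Deduction of Corollary~\ref{cor:monomial}]
The unitaries $fu_g$, with $f\in C(X,\{\pm1\})$ and $g\in G$, form a countable group generating $A$. Write this group as a quotient of $\mathbb F_\infty$, and restrict the resulting representation to $\ell^2(Gx_0)$ for some $x_0\in X$. The group acts by signed permutations and is transitive on the coordinate lines. The representation is therefore induced from a sign character of the stabilizer of $x_0$. It generates a copy of $A$, because $A$ is simple.
\end{proof}

\section{Construction of the groupoid}\label{sec:construction}

\subsection{Alphabets and labelled graphs}

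We define finite sets $Y_n$ and $S_n$ recursively, and write $\Gamma_n$ for the free group on $S_n$. Start with $S_0=\varnothing$. Given $S_{n-1}$, let $\Gamma_{n-1}$ act on
\[
 V_n=(\mathbb Z/(n+1)\mathbb Z)^{S_{n-1}},
\]
each generator translating by the corresponding basis vector. Choose a further finite $\Gamma_{n-1}$-set $U_n$, and put $Y_n=U_n\sqcup V_n$. The letters in $U_n$ are \emph{active}, and those in $V_n$ are \emph{terminal}. Finally, set
\[
 I_n=\{1,\ldots,m_n\}\times X_n,\qquad
 S_n=(S_{n-1}\times U_n)\sqcup\{t^+_{ij},t^-_{ij}:i,j\in I_n\},
\]
where the $t_{ij}^\pm$ are new symbols.

For $1\leq k\leq n$, we define two directed graphs $\Theta^\pm_{k,n}$ on the vertex set
\[
 L_{k,n}=I_k\times U_{k+1}\times\cdots\times U_n,
\]
with edges labelled by elements of $S_n$. The graph $\Theta^\pm_{k,k}$ has one edge from $j$ to $i$, labelled $t^\pm_{ij}$, for all $i,j\in I_k$. An edge of $\Theta^\pm_{k,n-1}$ from $w$ to $v$ with label $s$ gives, for each $u\in U_n$, an edge of $\Theta^\pm_{k,n}$ from $(w,u)$ to $(v,su)$ with label $(s,u)$.

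All indegrees and outdegrees equal $|I_k|$. For fixed $k$ and $n$, \emph{the edges of $\Theta^+_{k,n}$ and $\Theta^-_{k,n}$ have pairwise distinct labels}. Let $P^\pm_{k,n}$ be the matrix whose $(v,w)$-entry is the number of edges from $w$ to $v$, divided by $|I_k|$. We write $J$ for the orthogonal projection onto the constant functions.

\begin{lemma}\label{lem:choice}
The $\Gamma_{n-1}$-sets $U_n$ can be chosen so that, for every $n\geq1$:
\begin{enumerate}
\item[(U1)] $|V_n|\leq2^{-n-1}10^{-7}|U_n|$;
\item[(U2)] no nontrivial element of $\Gamma_{n-1}$ of length at most $n$ fixes a point of $U_n$;
\item[(U3)] $\|P^\pm_{k,n}-J\|\leq10^{-3}$ for $1\leq k\leq n$.
\end{enumerate}
\end{lemma}

The lemma is proved in Appendix~\ref{sec:random}, using random permutations. Fix such a choice.

\subsection{The action}

For $s\in S_{n-1}$ and $u\in Y_n$, define the \emph{section} $s|_u\in\Gamma_n$ to be the generator $(s,u)$ if $u$ is active, and $1$ if $u$ is terminal. Since $\Gamma_{n-1}$ is free, this extends uniquely to all its elements by the rule
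\begin{equation}\label{eq:cocycle}
 (gh)|_u=g|_{hu}\,h|_u.
\end{equation}
Sections at words are defined by iteration. Taking a section does not increase word length. At an active letter it preserves length, because forgetting the second coordinate of each generator recovers $g$ from $g|_u$.

By \eqref{eq:cocycle}, the formula
\[
 g(u_{n+1},u_{n+2},u_{n+3},\ldots)
 =(gu_{n+1},\ g|_{u_{n+1}}u_{n+2},\ g|_{u_{n+1}u_{n+2}}u_{n+3},\ \ldots)
\]
defines an action of $\Gamma_n$ on $Z_n=\prod_{j>n}Y_j$, which permutes the cylinders of each level. Let $G_n$ be the group of homeomorphisms of $X=X_n\times Z_n$ of the form
\[
 (v,z)\longmapsto(\sigma v,g_vz),\qquad \sigma\in\Sym(X_n),\quad g_v\in\Gamma_n.
\]
Then $G_n\subseteq G_{n+1}$, and we put $G=\bigcup_nG_n$. Property \eqref{it:sym} of Theorem~\ref{thm:matrices} is immediate. Property \eqref{it:fix} follows from the next lemma.

\begin{lemma}\label{lem:clopen}
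For every $g\in\Gamma_k$, the set of fixed points of $g$ in $Z_k$ is clopen.
\end{lemma}

\begin{proof}
Let $g$ have length $\ell\geq1$. Fix $n>\max\{k,\ell\}$ and a word $w\in Y_{k+1}\times\cdots\times Y_n$. We claim that $g|_w$ is either trivial or has no fixed point in $Y_{n+1}$. It follows that $g$ fixes either every point or no point of the cylinder of $w$, which proves the lemma.

If $w$ contains a terminal letter, then $g|_w=1$. Otherwise, write $w=w'u$ with $u\in U_n$. The element $g|_{w'}\in\Gamma_{n-1}$ has length $\ell$. By (U2), its reduced word traces a path from $u$ in $U_n$ with no repeated vertex. Hence $g|_w$ is a product of $\ell$ distinct generators of $\Gamma_n$, each with exponent $\pm1$. It therefore acts on $V_{n+1}$ by a nonzero translation. It has no fixed point in $U_{n+1}$ by (U2).
\end{proof}

\subsection{Approximate representations}

Let $A=\Cr(\cG)$, acting on $\ell^2(X)$ as in Subsection~\ref{subsec:germs}. Consider the $*$-algebras $\cA_n=\M_{X_n}\otimes\mathbb C\Gamma_n$, with unital connecting $*$-homomorphisms
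\begin{equation}\label{eq:connecting}
 \cA_n\to\cA_{n+1},\qquad
 e_{vw}\otimes g\longmapsto\sum_{u\in Y_{n+1}}e_{(v,gu),(w,u)}\otimes g|_u.
\end{equation}
They map compatibly to $A$, the element $e_{vw}\otimes g$ acting as the partial permutation $(w,z)\mapsto(v,gz)$. The union of their images is dense. We use the same symbol for an element of $\cA_j$ and its images, and $\|\cdot\|_A$ for the norm of its image in $A$.

Every character $\chi:\Gamma_n\to\mathbb T$ gives a representation
\[
 \pi_\chi=\operatorname{id}\otimes\chi:\cA_n\to\M_{X_n},
\]
which we apply entrywise to matrices. Choosing $\chi$ amounts to choosing an arbitrary phase for each element of $S_n$.

\begin{lemma}\label{lem:models}
For every rectangular matrix $b$ over some $\cA_j$, we have
\[
 \limsup_{n\to\infty}\ \sup_{\chi:\Gamma_n\to\mathbb T}\|\pi_\chi(b)\|\leq\|b\|_A.
\]
\end{lemma}

\begin{proof}
Fix $n\geq j$ and $z\in Z_{n+1}$. Since sections at terminal letters are trivial, the subspace $\ell^2(X_n\times V_{n+1}\times\{z\})$ is invariant under $\cA_n$. The Fourier transform on $V_{n+1}$ decomposes it as the sum of all $\pi_{\chi'}$ with $(\chi')^{n+2}=1$. Thus $\|\pi_{\chi'}(b)\|\leq\|b\|_A$ for these characters.

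Given any $\chi$, choose such a $\chi'$ with $|\chi(s)-\chi'(s)|\leq4/n$ for all $s\in S_n$. By \eqref{eq:connecting}, an element $e_{vw}\otimes g$ of $\cA_j$ becomes, in $\cA_n$, a partial permutation matrix whose nonzero entries are group elements of length at most $|g|$. Its images under $\pi_\chi$ and $\pi_{\chi'}$ therefore differ by at most $4|g|/n$. By linearity, $\|\pi_\chi(b)-\pi_{\chi'}(b)\|\leq C/n$, where $C$ depends only on $b$.
\end{proof}

\begin{remark}[Comparison with groups]\label{rem:groups}
Compressing to the copy of $\pi_\chi$ with $\chi=1$ in this proof gives unital completely positive maps $A\to\M_{X_n}$ that are multiplicative on the image of $\cA_n$. Hence the simple algebra $A$ is quasidiagonal, and its trace is amenable. The reduced $C^*$-algebra of a nonamenable group has no amenable trace, so $A$ is not a reduced group $C^*$-algebra.

By (U1) and (U2), the sequences in $Z_1$ with only active letters form an invariant set of positive measure on which $\Gamma_1$ acts freely. Thus a corner of $\pi_\tau(A)''$ contains a free group factor. An amenable trace on an exact $C^*$-algebra has injective von Neumann closure \cite[Section~4.3]{Brown}, so $A$ is not exact.
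\end{remark}

\section{Signs, phases and the obstruction}\label{sec:obstruction}

\subsection{Two topological lemmas}

The first lemma is the parametrization used in \cite{HobbyRice} and in the theory of necklace splitting.

\begin{lemma}\label{lem:necklace}
Let $L$ be a finite set and $q\geq1$. There is a continuous odd map $\xi:S^q\to[-1,1]^L$ such that, for every $p\in S^q$, at most $q$ coordinates of $\xi(p)$ lie outside $\{\pm1\}$.
\end{lemma}

\begin{proof}
Identify $L$ with $\{1,\ldots,N\}$. Given $p=(p_0,\ldots,p_q)$, divide $[0,N]$ into consecutive intervals of lengths $Np_0^2,\ldots,Np_q^2$. Let $\varphi_p$ equal the sign of $p_j$ on the $j$-th interval, and put $\xi(p)_v=\int_{v-1}^v\varphi_p$. The map $p\mapsto\varphi_p\in L^1[0,N]$ is continuous and odd. At most $q$ of the intervals $(v-1,v)$ contain a division point.
\end{proof}

The second is a Borsuk--Ulam theorem with a disc parameter. Put
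\[
 \Delta=\{z\in\mathbb C:|z-1|\leq\tfrac12\}.
\]

\begin{lemma}\label{lem:BU}
Let $\alpha:S^q\times\Delta\to\mathbb R^q$ and $\beta:S^q\times\Delta\to\mathbb C$ be continuous. Suppose that
\[
 \alpha(-p,z)=-\alpha(p,z),\qquad \beta(-p,z)=\beta(p,z),\qquad
 |\beta(p,z)-(1-z)|<\tfrac12
\]
for all $p,z$. Then $\alpha$ and $\beta$ have a common zero.
\end{lemma}

\begin{proof}
Let $\gamma$ be the tautological line bundle of $\mathbb{RP}^q$. The pair $(\alpha,\beta)$ is a section of $\gamma^{\oplus q}\oplus\mathbb R^2$ over the compact $(q+2)$-manifold $\mathbb{RP}^q\times\Delta$. The straight-line homotopy to the section
\[
 (p,z)\longmapsto\bigl((p_1,\ldots,p_q),\,1-z\bigr)
\]
has no zero on the boundary, where $|1-z|=\frac12$. The latter section has exactly one zero, and this zero is transverse. The number of zeros of a transverse section is invariant modulo two under homotopies without boundary zeros. Hence $(\alpha,\beta)$ cannot be nowhere zero.
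\end{proof}

\subsection{Rank-one projections from phases}

For $t\in[-1,1]$, put $\theta(t)=t+i\sqrt{1-t^2}\in\mathbb T$.

\begin{lemma}\label{lem:planted}
Let $P$ be a matrix with nonnegative entries, indexed by a set $L$ of size $N$, such that $\|P-J\|\leq10^{-3}$. Let $\xi\in[-1,1]^L$ have at most $10^{-6}N$ coordinates outside $\{\pm1\}$, and let $e$ be the orthogonal projection onto $\mathbb C\xi$. Then the matrix $K$ with entries $K_{vw}=\theta(\xi_v\xi_w)P_{vw}$ satisfies
\[
 \|K-e\|\leq6\cdot10^{-3}.
\]
\end{lemma}

\begin{proof}
Let $B$ be the set of exceptional coordinates, and let $D_\xi$ be the diagonal matrix with entries $\xi_v$. The $(v,w)$-entry of $K-D_\xi PD_\xi$ has modulus
\[
 P_{vw}\sqrt{1-\xi_v^2\xi_w^2}\leq P_{vw}\bigl(\ind_B(v)+\ind_B(w)\bigr).
\]
Entrywise domination bounds the operator norm, and $\|\ind_BJ\|=\sqrt{|B|/N}\leq10^{-3}$. Therefore
\[
 \|K-D_\xi PD_\xi\|\leq\|\ind_BP\|+\|P\ind_B\|\leq4\cdot10^{-3}.
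\]
Next, $\|D_\xi(P-J)D_\xi\|\leq10^{-3}$. Finally, $D_\xi JD_\xi=N^{-1}\|\xi\|^2e$ is within $10^{-6}$ of $e$.
\end{proof}

\subsection{Construction of a kernel vector}

\begin{proof}[Proof of Theorem~\ref{thm:matrices}]
Properties \eqref{it:fix} and \eqref{it:sym} were established in Section~\ref{sec:construction}. Fix $k\geq1$, and define elements of $\M_{m_k}(\cA_k)=\M_{I_k}\otimes\mathbb C\Gamma_k$ by
\[
 W^\pm=\frac1{|I_k|}\sum_{i,j\in I_k}e_{ij}\otimes t^\pm_{ij},\qquad
 c_k=1-W^+-W^-.
\]
Each of the $|I_k|$ diagonal entries of $(W^\pm)^*W^\pm$ equals $1/|I_k|$, and each $e_{jj}\otimes1$ has trace $1/|X_k|$. Hence $\tau((W^\pm)^*W^\pm)=1/|X_k|$, which gives \eqref{it:trace}.

\emph{Reduction to finite matrices.}
Suppose that \eqref{it:kernel} fails. By density, there are matrices $y,x,b$ over some $\cA_j$, with $j\geq k$, such that
\[
 \|y-c_k\|_A<\tfrac1{10},\qquad \bigl\|b\tbinom yx-1\bigr\|_A<1.
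\]
By Lemma~\ref{lem:models}, we can fix $n\geq j$ such that, for every character $\chi$ of $\Gamma_n$,
\begin{equation}\label{eq:finite}
 \|\pi_\chi(y)-\pi_\chi(c_k)\|<\tfrac1{10}
 \qquad\text{and}\qquad
 \ker\pi_\chi(y)\cap\ker\pi_\chi(x)=\{0\}.
\end{equation}
We will find a character for which the second statement is false.

The matrix $\pi_\chi(y)$ is indexed by $I_k\times Y_{k+1}\times\cdots\times Y_n$. Write this set as $L\sqcup R$, where $L=L_{k,n}$, and put $N=|L|$. By (U1),
\[
 \frac{N+|R|}N=\prod_{l=k+1}^n\Bigl(1+\frac{|V_l|}{|U_l|}\Bigr)
 \leq\exp(10^{-7}/2)\leq1+10^{-7}.
\]
The matrix $\pi_\chi(x)$ has $k|X_n|=10^{-7}(N+|R|)$ rows. Consequently,
\[
 q:=2\bigl(|R|+k|X_n|\bigr)\leq10^{-6}N.
\]
Let $\xi:S^q\to[-1,1]^L$ be given by Lemma~\ref{lem:necklace}.

\emph{Choice of the phases.}
For $z\in\Delta$, put
\[
 \omega_\pm(z)=\frac z{|z|}\Bigl(\frac{|z|}2\pm i\sqrt{1-\frac{|z|^2}4}\Bigr).
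\]
These numbers have modulus one, depend continuously on $z$, and have sum $z$. For $(p,z)\in S^q\times\Delta$, define a character $\chi=\chi_{p,z}$ of $\Gamma_n$ as follows. If $s\in S_n$ labels an edge of $\Theta^\pm_{k,n}$ from $w$ to $v$, set
\[
 \chi(s)=\omega_\pm(z)\,\theta\bigl(\xi(p)_v\,\xi(p)_w\bigr).
\]
Set $\chi(s)=1$ for all other generators. This is well defined because the edge labels are distinct. The character depends continuously on $(p,z)$, and $\chi_{-p,z}=\chi_{p,z}$.

By \eqref{eq:connecting}, for $v,w\in L$ the $(v,w)$-entry of $W^\pm$ at level $n$ is $|I_k|^{-1}$ times the sum of the labels of the edges of $\Theta^\pm_{k,n}$ from $w$ to $v$. The compression of $\pi_\chi(W^\pm)$ to $\ell^2(L)$ is therefore $\omega_\pm(z)K^\pm$, where $K^\pm$ is the matrix of Lemma~\ref{lem:planted} for $P^\pm_{k,n}$ and $\xi(p)$. That lemma applies by (U3).

Let $\eta=\xi(p)/\|\xi(p)\|$, let $e$ be the projection of $\ell^2(L)$ onto $\mathbb C\eta$, and let $T$ be the compression of $\pi_\chi(y)$ to $\ell^2(L)$. Using \eqref{eq:finite}, we obtain
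\begin{equation}\label{eq:T}
 T=1-ze+E,\qquad \|E\|\leq\tfrac1{10}+12\cdot10^{-3}<\tfrac18.
\end{equation}

\emph{Elimination of the complement of $\eta$.}
Put $f=1-e$. By \eqref{eq:T}, the operator $fTf$ is invertible on $f\ell^2(L)$, with inverse of norm at most $8/7$, and $fT\eta=fE\eta$. Define
\[
 \zeta=\eta-(fTf)^{-1}fT\eta\in\ell^2(L).
\]
Then $e\zeta=\eta$, so $\zeta\neq0$, and $\|\zeta\|\leq8/7$. Moreover $fT\zeta=0$. Hence $T\zeta=\beta\eta$, where
\[
 \beta=1-z+\langle E\zeta,\eta\rangle,\qquad |\beta-(1-z)|\leq\tfrac17.
\]

\emph{The remaining equations.}
Extend $\zeta$ by zero on $R$, and put
\[
 \alpha=\bigl(\ind_R\,\pi_\chi(y)\zeta,\ \pi_\chi(x)\zeta\bigr)\in\mathbb C^{|R|+k|X_n|}=\mathbb R^q.
\]
All these objects depend continuously on $(p,z)$. Replacing $p$ by $-p$ leaves $\chi$, $e$ and $T$ unchanged, and changes the signs of $\eta$ and $\zeta$. Thus $\alpha$ is odd in $p$ and $\beta$ is even in $p$.

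By Lemma~\ref{lem:BU}, there is a parameter at which $\alpha=0$ and $\beta=0$. For this parameter, $\pi_\chi(y)\zeta$ vanishes on both $L$ and $R$, and $\pi_\chi(x)\zeta=0$. This contradicts \eqref{eq:finite} and proves \eqref{it:kernel}.
\end{proof}

\section{Crossed products by amenable groups}\label{sec:amenable}

We now replace the free groups of sections by free abelian groups, and the expanders by fixed points. The tori of representations then come from isotropy. In this section, the symbols $X_n$ and $Y_n$ denote new sets.

For an abelian group $T$ and a finite set $\Omega$, we regard an element $h$ of the wreath product $T\wr\Sym(\Omega)$ as a permutation of $\Omega$ together with sections $h|_v\in T$, subject to $(hh')|_v=h|_{h'v}+h'|_v$.

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
\emph{The group.}
Let $T_0=\mathbb Z^4$, and let $X_0$ be a point. Given $T_n$ and $X_n$, put
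\[
 H_n=T_n\wr\Sym(X_n),\qquad Q_n=\bigl(T_n/(n+2)T_n\bigr)\wr\Sym(X_n).
\]
Let $k_n=2^{n+2}|Q_n|$, and define
\[
 Y_{n+1}=\{1,\ldots,k_n\}\sqcup Q_n,\qquad
 X_{n+1}=X_n\times Y_{n+1},\qquad T_{n+1}=T_n^{k_n}.
\]
The group $H_n$ acts trivially on $\{1,\ldots,k_n\}$ and by left translation on its finite quotient $Q_n$. Let it act diagonally on $X_{n+1}$, with sections
\[
 h|_{(v,j)}=\iota_j(h|_v)\quad(1\leq j\leq k_n),\qquad
 h|_{(v,u)}=0\quad(u\in Q_n),
\]
where $\iota_j:T_n\to T_{n+1}$ is the $j$-th coordinate inclusion. This defines an embedding $H_n\to H_{n+1}$. The union $H=\bigcup_nH_n$ is countable, and it is amenable because each $H_n$ is virtually abelian.

\emph{The action.}
The projection $X_{n+1}\to X_n$ is $H_n$-equivariant. Hence $H$ acts on the Cantor set $X=\varprojlim X_n$. Since $H_n$ is transitive on $X_n$, the action is minimal, and the product of the uniform measures is its only invariant probability measure.

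Let $1\neq h\in H$. The integer coordinates of the sections of $h$ in $H_n$ are bounded independently of $n$. Thus $h$ has nontrivial image in $Q_n$ for all large $n$, and it moves every point whose $(n+1)$-st coordinate lies in $Q_n$. Its fixed set therefore has empty interior, so the action is topologically free. By \cite{AS}, the nuclear algebra
\[
 B=C(X)\rtimes H=\varinjlim\, C(X_n)\rtimes H_n
\]
is simple.

\emph{The obstruction.}
Identify $C^*(H_0)$ with $C(\mathbb T^2\times\mathbb T^2)$. Let $p$ be a projection over this algebra representing the sum of the two coordinate pullbacks of a line bundle of degree one on $\mathbb T^2$. It has constant rank two, so every tracial state of $B$ takes the value $2$ on $p$. We claim that $1\not\precsim p$.

Otherwise, the unit is equivalent to a subprojection of $p$ over some $C(X_n)\rtimes H_n$. For $\chi\in\widehat{T_n}$, this algebra acts on $\ell^2(X_n)$ by
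\[
 h\,\delta_v=\chi(h|_v)\,\delta_{hv},
\]
with $C(X_n)$ acting diagonally. As $\chi$ varies, $p$ defines a vector bundle $\mathcal E$ of rank $2|X_n|$ over $\widehat{T_n}$ with a trivial summand of rank $|X_n|$. Its Chern classes $c_i(\mathcal E)$ therefore vanish for $i>|X_n|$.

Put $K=k_0\cdots k_{n-1}$, so that $\widehat{T_n}=(\mathbb T^4)^K$. The group $H_0$ fixes the $K$ points of $X_n$ that have no coordinate in any $Q_j$, and acts on the corresponding lines through the $K$ coordinates of $\chi$. On the remaining points its sections vanish, so its action there is independent of $\chi$. Hence $\mathcal E$ is the sum of a trivial bundle and $2K$ line bundles of degree one, pulled back from distinct factors of $(\mathbb T^2)^{2K}$. By the K\"unneth formula, $c_{2K}(\mathcal E)\neq0$. However,
\[
 \frac{|X_n|}K=\prod_{j<n}(1+2^{-j-2})\leq e^{1/2}<2.
\]
This contradiction proves the claim. Thus $B$ fails strict comparison of projections by traces. A simple, unital, exact, $\mathcal Z$-stable algebra has this property \cite{Rordam}, so $B$ is not $\mathcal Z$-stable.
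\end{proof}

\appendix

\section{Choice of the permutations}\label{sec:random}

Fix a finite set $S$ with at least two elements. Let $(\sigma_s)_{s\in S}$ be independent uniformly random permutations of $\{1,\ldots,N\}$, and let $\sigma_s^0$ be the restriction of the permutation matrix of $\sigma_s$ to the vectors of sum zero. Write $\lambda$ for the regular representation of the free group on $S$. We use the following three facts.

\begin{enumerate}
\item\label{fact:cycles} \emph{Short cycles.}
For fixed $n$, the numbers of cycles of lengths $1,\ldots,n$ in the Schreier multigraph of $(\sigma_s)$ converge in distribution, as $N\to\infty$, to independent Poisson variables \cite{DJPP}. In particular, the probability that there is no such cycle has a positive limit.

\item\label{fact:strong} \emph{Strong convergence.}
For fixed square matrices $a_s$, Bordenave and Collins \cite{BC} proved that
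\[
 \Bigl\|\sum_sa_s\otimes\sigma_s^0\Bigr\|\longrightarrow\Bigl\|\sum_sa_s\otimes\lambda(s)\Bigr\|
\]
in probability as $N\to\infty$.

\item\label{fact:HP} \emph{The free bound.}
By \cite[Proposition~1.1]{HP},
\[
 \Bigl\|\sum_sa_s\otimes\lambda(s)\Bigr\|
 \leq2\max\Bigl\{\Bigl\|\sum_sa_s^*a_s\Bigr\|^{1/2},\Bigl\|\sum_sa_sa_s^*\Bigr\|^{1/2}\Bigr\}.
\]
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:choice}]
We argue by induction on $n$. Condition (U3) always holds for $k=n$, since $P^\pm_{n,n}=J$. For $n=1$, the group $\Gamma_0$ is trivial and any sufficiently large set $U_1$ works.

For $n\geq2$, take $U_n=\{1,\ldots,N\}$, with the generators in $S_{n-1}$ acting by random permutations. Condition (U1) holds for large $N$. A fixed point of a nontrivial word of length at most $n$ produces a cycle of length at most $n$. By \eqref{fact:cycles}, the probability of (U2) is therefore bounded away from zero for large $N$.

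Fix $k<n$ and a sign. If $s$ labels an edge of $\Theta^\pm_{k,n-1}$ from $w$ to $v$, put $a_s=|I_k|^{-1}e_{vw}$. Otherwise put $a_s=0$. Then
\[
 P^\pm_{k,n}=\sum_sa_s\otimes\sigma_s,\qquad
 \sum_sa_s^*a_s=\sum_sa_sa_s^*=|I_k|^{-1}1.
\]
On the functions that are constant in the last coordinate, $P^\pm_{k,n}-J$ acts as $P^\pm_{k,n-1}-J$, whose norm is at most $10^{-3}$ by induction. On the orthogonal complement it acts as $\sum_sa_s\otimes\sigma_s^0$. By \eqref{fact:strong} and \eqref{fact:HP}, the norm of this operator converges in probability to a number at most
\[
 2|I_k|^{-1/2}\leq2\cdot10^{-7/2}<10^{-3}.
\]
There are finitely many choices of $k$ and the sign, so (U3) holds with probability tending to one. For large $N$, some choice of permutations satisfies all three conditions.
\end{proof}

\end{document}
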